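\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Ss}{\mathcal S}
\newcommand{\mumax}{\mu_{\max}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\capa}{cap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

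\begin{document}
\title[Flat tori and tensor products]{Transition densities on flat tori and Bost's conjecture on tensor products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bost's conjecture that the tensor product of two semistable Hermitian vector bundles over the ring of integers of a number field is semistable. This includes the case of Euclidean lattices. We write $p_t(x)=p_t(0)e^{-\delta_t^2(x)}$ for the density of Brownian motion on the torus dual to a lattice. Integrating the quadratic part of $\delta_t^2$ in time, we obtain a symmetric operator which bounds the covolume of every sublattice from below. Its Hilbert--Schmidt norm is controlled by the diagonal term $p_t(0)$. In an $r$-th tensor power the normalized norm is $O(\sqrt r)$, whereas an extremal counterexample would force it to grow linearly in $r$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

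Brownian motion on a circle already shows the mechanism which we are going to use. For $a>0$ the characters of $\R/a^{-1}\Z$ are indexed by the lattice $a\Z$. If the characteristic exponent is $\psi(\xi)=\pi\xi^2$, the density with respect to normalized Haar measure is
\[
 p_t(x)=\sum_{\xi\in a\Z}e^{-\pi t\xi^2}e^{2\pi i\xi x}
 =\frac1{a\sqrt t}\sum_{y\in a^{-1}\Z}e^{-\pi(x-y)^2/t}.
\]
We use the notation of Jacob, Knopova, Landwehr and Schilling \cite{JKLS}, who proposed to read the density of a symmetric L\'evy process as a Gaussian,
\begin{equation}\label{gauss}
 p_t(x)=p_t(0)\,e^{-\delta_t^2(x)},
\end{equation}
where $p_t(0)$ is a volume term and $\delta_t$ is a time-dependent distance on the state space. On the circle we have $\sqrt t\,p_t(0)\to1/a$ as $t\to0$. If we expand $\delta_t^2(x)=\pi A_tx^2+O(x^4)$, the heat equation gives $A_t=-2\partial_t\log p_t(0)$. Hence
\begin{equation}\label{Hcircle}
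 H:=\lim_{t\to0}\Big(\frac12\int_t^\infty A_s\,ds+\frac12\log t\Big)=-\log a .
\end{equation}
For a product of circles $A_t$ is a matrix, and the same limit is the diagonal matrix with entries $-\log a_1,\dots,-\log a_n$. Its trace is the logarithm of the volume of the torus. The matrix itself records how this volume is shared among the directions.

Our aim is to define this matrix for every flat torus and to apply it to a problem in the geometry of numbers. The \emph{slope} of a Euclidean lattice $E$ of rank $n$ is $\mu(E)=-\frac1n\log\covol(E)$. The largest slope of a non-zero sublattice is denoted by $\mumax(E)$, and $E$ is \emph{semistable} if $\mumax(E)=\mu(E)$. These notions are due to Stuhler \cite{Stu} and Grayson \cite{Gra}. They extend to Hermitian vector bundles over the ring of integers of a number field, see Section~\ref{aux}. For vector bundles on a compact Riemann surface, tensor products preserve semistability by the theorem of Narasimhan and Seshadri \cite{NS}. In 1997 Bost conjectured the arithmetic analogue, cf.\ \cite{And,BC}. We prove it.

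\begin{theorem}\label{main}
Let $K$ be a number field and let $E$ and $F$ be non-zero Hermitian vector bundles over its ring of integers. Then
\begin{equation}\label{bost}
 \mumax(E\otimes F)=\mumax(E)+\mumax(F).
\end{equation}
In particular, $E\otimes F$ is semistable whenever $E$ and $F$ are.
\end{theorem}

For $K=\Q$ this says that if all sublattices of $E$ and of $F$ have covolume at least one, then so have all sublattices of $E\otimes F$.

The two factors in \eqref{gauss} are treated in turn. In Section~\ref{diag} we estimate the diagonal term for high tensor powers. In Section~\ref{off} we define the operator $H$ of \eqref{Hcircle} for an arbitrary lattice and show that
\begin{equation}\label{linear}
 -\log\covol(U)\leq\tr(P_UH)
\end{equation}
for every sublattice $U$, where $P_U$ is the orthogonal projection onto the span of $U$. We also bound $\tr H^2$ in terms of $p_t(0)$. Only the quadratic part of $\delta_t^2$ enters $H$, and the triangle inequality for $\delta_t$ is never needed.

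The right-hand side of \eqref{linear} is an inner product in a Hilbert space, so that orthogonality becomes available. In Section~\ref{bal} we consider submodules $W\subset E\otimes F$ for which both partial traces of $P_W$ are scalar. Such a $W$ has $r^2$ copies in $E^{\otimes r}\otimes F^{\otimes r}$, and their centred projections are pairwise orthogonal. Since the normalized trace of $H^2$ is only $O(r)$, the slope of $W$ cannot exceed that of $E\otimes F$. In Section~\ref{proof} we show that an extremal counterexample to \eqref{bost} would contain a submodule of this kind with larger slope. Section~\ref{cons} gives some consequences, and Section~\ref{out} points out a question which we leave open.

Let us compare Theorem~\ref{main} with earlier work. The inequality ``$\geq$'' in \eqref{bost} is immediate. The converse inequality was known up to an error which is logarithmic in the ranks, see Bost and K\"unnemann \cite{BK}, Chen \cite{Che}, Andr\'e \cite{And}, and Gaudron and R\'emond \cite{GR}. To our knowledge the smallest general error is that of Bost and Chen \cite{BC}, namely $\frac12\sum_{2\leq k\leq n}1/k$, where $n$ is the smaller of the two ranks. They also proved \eqref{bost} for $\rk E\cdot\rk F\leq9$. Further cases, under assumptions on the automorphism groups, are due to Coulangeon and Nebe \cite{CN} and to R\'emond \cite{Rem}.

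Several tools are borrowed. The correlation inequality behind Lemma~\ref{contr} is due to Regev and Stephens-Davidowitz \cite{RSD17}, and its proof is an instance of Ginibre's duplication of variables \cite{Gin}. Lemma~\ref{Aid} and the estimate behind Lemma~\ref{subadd} are standard for theta series, cf.\ Banaszczyk \cite{Ban} and Bost \cite{Bos}. The scheme of maximizing over semistable lattices and splitting at the boundary comes from Shapira and Weiss \cite{SW}, and it was used for the reverse Minkowski theorem in \cite{RSD24}. The condition on partial traces is the moment map condition of Kempf and Ness \cite{KN}. The orthogonality in Section~\ref{bal} is the one familiar from Hoeffding's $U$-statistics \cite{Hoe}. What we add is the operator $H$ and the comparison of $r^2$ with $r$ which it permits.

\begin{notation}
For symmetric operators, $X\preceq Y$ means that $Y-X$ is positive semidefinite. We often use that $\tr(XY)\geq0$ if $X,Y\succeq0$. The identity is $I$, and $\xi\xi^\top$ is the operator $x\mapsto(\xi\cdot x)\xi$. A superscript, as in $p_t^U$, indicates the lattice to which an object belongs, and a star refers to the dual lattice.
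\end{notation}

\section{Auxiliary results}\label{aux}

\subsection*{Euclidean lattices}
A \emph{lattice} is a discrete subgroup $\Lambda$ of a Euclidean space, regarded inside its linear span $V$. We put
\[
 \chi(\Lambda):=-\log\covol(\Lambda),\qquad
 \Lambda^*:=\{y\in V:\ y\cdot\xi\in\Z\text{ for all }\xi\in\Lambda\}.
\]
A \emph{sublattice} is any subgroup $U\subset\Lambda$. It is \emph{saturated} if $\Lambda/U$ is torsion free, and then we identify $\Lambda/U$ with the lattice $(I-P_U)\Lambda$. In this case $\chi(\Lambda)=\chi(U)+\chi(\Lambda/U)$, and $(\Lambda/U)^*$ is a saturated sublattice of $\Lambda^*$ with quotient $U^*$.

Consider the lattices of a given rank and a given covolume whose non-zero vectors have length at least one. By \emph{Mahler's compactness theorem}, every sequence of such lattices has a subsequence admitting bases whose Gram matrices converge to a positive definite matrix. In particular, the lengths of the non-zero vectors in the duals of these lattices have a common positive lower bound.

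\subsection*{Hermitian vector bundles}
Let $K$ be a number field with degree $d$, discriminant $\Delta$ and ring of integers $\Oo$. The letter $\sigma$ runs through all $d$ embeddings $K\to\C$. A \emph{Hermitian vector bundle}, or briefly a \emph{bundle}, is a finitely generated projective $\Oo$-module $E$ together with Hermitian inner products on the spaces $E_\sigma=E\otimes_{\Oo,\sigma}\C$, compatible with complex conjugation. Submodules, torsion-free quotients and tensor products over $\Oo$ carry the induced, quotient and tensor inner products.

With the norm $|x|^2=\sum_\sigma\|x\|_\sigma^2$, a bundle $E$ is a lattice in the Euclidean space $E_\R=E\otimes_\Z\R$ of dimension $d\rk E$. The complexification of $E_\R$ is the orthogonal sum $\bigoplus_\sigma E_\sigma$. The \emph{slope} of $E\neq0$ is
\begin{equation}\label{slope}
 \mu(E):=\frac{\chi(E)}{d\rk E}+\frac{\log|\Delta|}{2d}.
\end{equation}
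This is the Arakelov degree of $E$ divided by $d\rk E$. On a first reading one may take $K=\Q$, where bundles are just lattices.

\subsection*{Semistability}
As before, $\mumax(E)$ is the supremum of the slopes of the non-zero submodules, and $E$ is semistable if $\mumax(E)=\mu(E)$. Bundles of rank one are semistable. We need the following standard facts, see \cite{Stu,Gra,BC}.
\begin{enumerate}[\quad\upshape (S1)]
\item $\mu(E\otimes F)=\mu(E)+\mu(F)$. If $E'\subset E$ is saturated, then $E'\otimes F$ is saturated in $E\otimes F$, and the quotient is isometric to $(E/E')\otimes F$.
\item If $0\neq E'\subsetneq E$ is saturated, then $\mumax(E)\leq\max\{\mumax(E'),\mumax(E/E')\}$.
\item For each $c\in\R$ only finitely many submodules have slope at least $c$. There is a unique chain $0=E_0\subsetneq\dots\subsetneq E_k=E$ of saturated submodules whose successive quotients are semistable with strictly decreasing slopes. This is the \emph{Harder--Narasimhan filtration}, and $\mu(E_1)=\mumax(E)$.
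\item For $0\neq x\in E$ we have $\mu(\Oo x)=-\frac1d\sum_\sigma\log\|x\|_\sigma$. Hence $|x|\geq e^{-\mumax(E)}$.
\item Multiplying all norms by $e^u$ lowers all slopes by $u$. If all norms are changed by factors between $e^{-\varepsilon}$ and $e^\varepsilon$, the slope of each submodule changes by at most $\varepsilon$.
\end{enumerate}
We write $\Ss_n$ for the class of semistable bundles of rank $n$ and slope zero.

\begin{lemma}\label{compact}
Every sequence in $\Ss_n$ has a subsequence whose members can be identified with one $\Oo$-module in such a way that the inner products converge. The limit belongs to $\Ss_n$.
\end{lemma}
\begin{proof}
The underlying lattices have covolume $|\Delta|^{n/2}$, and by (S4) their non-zero vectors have length at least one. By Mahler's theorem we may pass to a subsequence and identify them with $\Z^{dn}$, so that the Gram matrices converge to a positive definite matrix.

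Multiplication by $a\in\Oo$ has operator norm $\max_\sigma|\sigma(a)|$ on every bundle. It is therefore represented by a bounded sequence of integer matrices. Since $\Oo$ is finitely generated over $\Z$, the module structure is constant along a further subsequence. The subspaces $E_\sigma\subset\C^{dn}$ are then fixed. Their inner products are restrictions of the Hermitian forms given by the Gram matrices, so they converge to inner products. By (S5) the limit satisfies $\mu=\mumax=0$.
\end{proof}

\section{The diagonal term $p_t(0)$ as a measure of volume}\label{diag}

Let $\Lambda$ be a lattice in a space $V$ of dimension $D$. It is the character group of the torus $\T=V/\Lambda^*$. Brownian motion on $\T$ with characteristic exponent $\psi(\xi)=\pi|\xi|^2$ has, with respect to normalized Haar measure, the density
\begin{equation}\label{poisson}
 p_t(x)=\sum_{\xi\in\Lambda}e^{-\pi t|\xi|^2}\cos(2\pi\xi\cdot x)
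 =e^{\chi(\Lambda)}\,t^{-D/2}\sum_{y\in\Lambda^*}e^{-\pi|x-y|^2/t}.
\end{equation}
The second equality is Poisson's summation formula. Thus $0<p_t(x)\leq p_t(0)$, and
\begin{equation}\label{RR}
 \log p_t(0)=\chi(\Lambda)-\tfrac D2\log t+\log p^*_{1/t}(0)\geq\chi(\Lambda)-\tfrac D2\log t .
\end{equation}
As in \cite[Theorem 4.1]{JKLS}, Fubini's theorem expresses $p_t(0)$ through the volumes of the balls of the metric $\sqrt{t\psi}$. Here volume means counting measure:
\begin{equation}\label{balls}
 p_t(0)=\int_0^\infty\#\{\xi\in\Lambda:\ t\psi(\xi)<s\}\,e^{-s}\,ds .
\end{equation}

\begin{definition}
For a lattice $\Lambda$ we set
\[
 \Ee(\Lambda):=\int_1^\infty\big(\log p_t(0)+\log p_t^*(0)\big)\,\frac{dt}t .
\]
For a bundle, $\Ee$ refers to the underlying lattice.
\end{definition}

The integrand is non-negative and decays exponentially. By \eqref{RR}, $\Ee(\Lambda)$ measures how far $\log p_t(0)$ lies above its small-time asymptote for $t\leq1$, and above its limit $0$ for $t\geq1$.

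\begin{lemma}\label{subadd}
If $U\subset\Lambda$ is saturated, then $\Ee(\Lambda)\leq\Ee(U)+\Ee(\Lambda/U)$.
\end{lemma}
\begin{proof}
Let $a$ vary in the span of $U$. By \eqref{poisson}, the function $a\mapsto\sum_{\xi\in U}e^{-\pi t|\xi+a|^2}$ is a positive multiple of $p_{1/t}^{U^*}$, so it is largest at $a=0$. Summing over the cosets of $U$ in $\Lambda$ and using Pythagoras' theorem, we get
\[
 p_t^\Lambda(0)\leq p_t^U(0)\,p_t^{\Lambda/U}(0).
\]
The same argument applies to $(\Lambda/U)^*\subset\Lambda^*$, whose quotient is $U^*$. Now take logarithms and integrate.
\end{proof}

\begin{lemma}\label{line}
There is a constant $C_K$, depending only on $K$, such that every bundle $L$ of rank one satisfies $\Ee(L)\leq C_K\big(1+\mu(L)^2\big)$.
\end{lemma}
\begin{proof}
Put $u=\mu(L)$. The rescaled bundle $\Gamma=e^uL$ has slope zero. It has covolume $|\Delta|^{1/2}$ and, by (S4), no non-zero vector shorter than one. By Mahler's theorem there is $c=c(K)>0$ such that all non-zero vectors of $\Gamma$ and of $\Gamma^*$ have length at least $c$.

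Packing balls of radius $c/2$ shows that either lattice has at most $(1+2R/c)^d$ points of norm at most $R$. By \eqref{balls} and the triangle inequality in $L^d(e^{-s}ds)$, both lattices satisfy
\[
 p_t(0)\leq\int_0^\infty\Big(1+\frac2c\sqrt{\frac s{\pi t}}\Big)^de^{-s}\,ds\leq\big(1+b\,t^{-1/2}\big)^d,\qquad t>0,
\]
with $b=b(K)$. Passing to $L=e^{-u}\Gamma$ and $L^*=e^u\Gamma^*$ replaces $t$ by $e^{-2u}t$ and $e^{2u}t$, respectively. Therefore
\[
 \Ee(L)\leq2d\int_{e^{-2|u|}}^\infty\log\big(1+b\,t^{-1/2}\big)\,\frac{dt}t\leq C_K(1+u^2).\qedhere
\]
\end{proof}

The next estimate does not require semistability.

\begin{proposition}\label{power}
Let $E$ and $F$ be bundles of slope zero and put $Z_r=E^{\otimes r}\otimes F^{\otimes r}$. There is a constant $v=v(E,F)$ such that
\[
 \Ee(Z_r)\leq C_K\,(1+rv)\rk Z_r\qquad\text{for all }r\geq1.
\]
\end{proposition}
\begin{proof}
Choose chains of saturated submodules in $E$ and $F$ whose successive quotients $L_1,\dots,L_n$ and $M_1,\dots,M_m$ have rank one. Since $\chi$ is additive, $\sum_a\mu(L_a)=\sum_b\mu(M_b)=0$. Put
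\[
 v:=\frac1n\sum_a\mu(L_a)^2+\frac1m\sum_b\mu(M_b)^2 .
\]
By repeated use of (S1), $Z_r$ has a chain of saturated submodules whose successive quotients are the $(nm)^r$ bundles
\[
 L_{a_1}\otimes\dots\otimes L_{a_r}\otimes M_{b_1}\otimes\dots\otimes M_{b_r}.
\]
If the indices are chosen independently and uniformly, the slope of this bundle is a sum of $2r$ independent centred random variables. Its mean square is $rv$. The claim follows from Lemmas~\ref{subadd} and~\ref{line}.
\end{proof}

\section{On the behaviour of $p_t(x)$ near the diagonal}\label{off}

We turn to the second factor in \eqref{gauss}. Let $\rho_t$ be the probability measure on $\Lambda$ with weights $e^{-t\psi(\xi)}/p_t(0)$. Then
\begin{equation}\label{delta}
 e^{-\delta_t^2(x)}=\frac{p_t(x)}{p_t(0)}=\int\cos(2\pi\xi\cdot x)\,\rho_t(d\xi),
\end{equation}
and Taylor expansion at the origin gives
\begin{equation}\label{A}
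 \delta_t^2(x)=\pi\,x\cdot A_tx+O(|x|^4),\qquad A_t:=2\pi\int\xi\xi^\top\rho_t(d\xi).
\end{equation}
For a sublattice $U\subset\Lambda$ we use the integrals in \eqref{delta} and \eqref{A}, with $\rho_t^U$ in place of $\rho_t$, to define $\delta_t^U$ and $A_t^U$ on all of $V$. Note that $P_UA_t^U=A_t^U$.

\begin{lemma}\label{Aid}
For all $t>0$ we have
\[
 \tr A_t=-2\,\partial_t\log p_t(0)\qquad\text{and}\qquad A_t=t^{-1}I-t^{-2}A^*_{1/t},
\]
where $A^*_{1/t}$ belongs to $\Lambda^*$. In particular, $0\preceq A_t\preceq t^{-1}I$.
\end{lemma}
\begin{proof}
The first identity follows by differentiating the series for $p_t(0)$. For the second we compute the Hessian of $p_t(x)/p_t(0)$ at $x=0$ from the two series in \eqref{poisson}. The results are $-2\pi A_t$ and $-2\pi t^{-1}I+2\pi t^{-2}A^*_{1/t}$.
\end{proof}

The torus belonging to a sublattice is a quotient of $\T$. The next lemma, which is essentially contained in \cite{RSD17}, says that the quotient map does not increase $\delta_t$.

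\begin{lemma}\label{contr}
For every sublattice $U\subset\Lambda$ we have $\delta_t^U\leq\delta_t$ on $V$. Consequently, $A_t^U\preceq A_t$.
\end{lemma}
\begin{proof}
Fix $x,y\in V$. Put $c_x(\xi)=\cos(2\pi\xi\cdot x)$ and $g(\zeta)=\sin(\pi\zeta\cdot x)\sin(\pi\zeta\cdot y)$. If $\xi,\eta$ are independent with law $\rho_t$, the formula for a difference of cosines gives
\[
 \Cov_{\rho_t}(c_x,c_y)
 =\tfrac12\,\mathbb E\big[(c_x(\xi)-c_x(\eta))(c_y(\xi)-c_y(\eta))\big]
 =2\,\mathbb E\big[g(\xi+\eta)\,g(\xi-\eta)\big].
\]
The map $(\xi,\eta)\mapsto(\xi+\eta,\xi-\eta)$ is a bijection from $\Lambda^2$ onto the set of pairs in $\Lambda^2$ which are congruent modulo $2\Lambda$. Moreover, $|\xi|^2+|\eta|^2=\frac12|\xi+\eta|^2+\frac12|\xi-\eta|^2$. Hence
\[
 \Cov_{\rho_t}(c_x,c_y)=\frac2{p_t(0)^2}\sum_{C\in\Lambda/2\Lambda}\Big(\sum_{\zeta\in C}g(\zeta)\,e^{-\pi t|\zeta|^2/2}\Big)^2\geq0 .
\]
Now integrate in $y$ with respect to the normalized Haar measure of the compact group $\{y\in\T:\ \xi\cdot y\in\Z\text{ for all }\xi\in U\}$. By Pontryagin duality the average of $c_y$ is the indicator function $\mathbf 1_U$, so $\Cov_{\rho_t}(c_x,\mathbf 1_U)\geq0$. Since $\rho_t^U$ is $\rho_t$ conditioned on $U$, this means that $\int c_x\,d\rho_t^U\geq\int c_x\,d\rho_t$. The assertions follow from \eqref{delta} and \eqref{A}.
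\end{proof}

\begin{definition}
For a lattice $\Lambda$ we define symmetric operators on $V$ by
\[
 Q_t:=\frac12\int_t^\infty A_s\,ds\qquad\text{and}\qquad H:=Q_1-Q_1^*,
\]
where $Q_t^*$ is the operator $Q_t$ of the lattice $\Lambda^*$.
\end{definition}

Since $p_t(0)\to1$ as $t\to\infty$, Lemma~\ref{Aid} shows that the integral converges and that
\begin{equation}\label{trQ}
 Q_t\succeq0,\qquad\tr Q_t=\log p_t(0).
\end{equation}

\begin{theorem}\label{oper}
Let $\Lambda$ be a lattice and let $U\subset\Lambda$ be a sublattice. Then
\begin{enumerate}[\quad\upshape a)]
\item $\log p_t^U(0)\leq\tr(P_UQ_t)$ for all $t>0$;
\item $\chi(U)\leq\tr(P_UH)$ and $\chi(\Lambda)=\tr H$;
\item $\tr H^2\leq\Ee(\Lambda)$.
\end{enumerate}
\end{theorem}
\begin{proof}
a) By Lemma~\ref{contr}, $\tr A_s^U=\tr(P_UA_s^U)\leq\tr(P_UA_s)$. Integrate over $s>t$ and use \eqref{trQ} for the lattice $U$.

b) Inequality \eqref{RR} for $U$, combined with a), gives
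\[
 \chi(U)\leq\log p_t^U(0)+\tfrac12(\tr P_U)\log t\leq\tr\big(P_U\big(Q_t+\tfrac12(\log t)I\big)\big).
\]
For $t<1$ we find from Lemma~\ref{Aid} that
\begin{align*}
 Q_t+\tfrac12(\log t)I
 &=Q_1+\frac12\int_t^1\big(A_s-s^{-1}I\big)\,ds\\
 &=Q_1-\frac12\int_t^1s^{-2}A^*_{1/s}\,ds
 =Q_1-\frac12\int_1^{1/t}A_s^*\,ds .
\end{align*}
This tends to $H$ as $t\to0$, in agreement with \eqref{Hcircle}, and the inequality follows. By \eqref{trQ} and \eqref{RR}, $\tr H=\log p_1(0)-\log p_1^*(0)=\chi(\Lambda)$.

c) Since $A_t\preceq t^{-1}I$ and $Q_t\succeq0$,
\[
 -\partial_t\tr Q_t^2=\tr(A_tQ_t)\leq t^{-1}\tr Q_t=t^{-1}\log p_t(0).
\]
As $Q_t\to0$ for $t\to\infty$, we obtain $\tr Q_1^2\leq\int_1^\infty\log p_t(0)\,dt/t$. The same holds for $\Lambda^*$. Finally $\tr(Q_1Q_1^*)\geq0$, so that $\tr H^2\leq\tr Q_1^2+\tr(Q_1^*)^2\leq\Ee(\Lambda)$.
\end{proof}

\begin{example}
\textbf{a)} The operator $H$ commutes with all isometries of $\Lambda$. If these act irreducibly on $V$, then $H$ is scalar, and Theorem~\ref{oper}\,b) recovers the known fact that $\Lambda$ is semistable.

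\smallskip\noindent\textbf{b)} Let $U_1,\dots,U_k$ be sublattices and let $c_i\geq0$ satisfy $\sum_ic_iP_{U_i}\preceq I$. Then Theorem~\ref{oper}\,a) gives $\prod_ip_t^{U_i}(0)^{c_i}\leq p_t(0)$, an inequality of Brascamp--Lieb type for return densities.
\end{example}

\section{Balanced submodules of a tensor product}\label{bal}

Let $E$ and $F$ be bundles of ranks $n$ and $m$, and let $W\subset E\otimes F$ be a non-zero submodule. Denote by $P_\sigma$ the orthogonal projection of $E_\sigma\otimes F_\sigma$ onto $W_\sigma$, and put
\begin{equation}\label{Rdef}
 \alpha:=\frac{\rk W}{nm},\qquad R_\sigma:=P_\sigma-\alpha I .
\end{equation}
Thus $\tr R_\sigma=0$. The partial trace $\tr_FR_\sigma$ is the operator on $E_\sigma$ determined by
\[
 \tr\big((\tr_FR_\sigma)X\big)=\tr\big(R_\sigma(X\otimes I)\big)\qquad\text{for all operators $X$ on $E_\sigma$}.
\]
The operator $\tr_ER_\sigma$ on $F_\sigma$ is defined in the same way.

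\begin{definition}
We call $W$ \emph{balanced} if $\tr_FR_\sigma=0$ and $\tr_ER_\sigma=0$ for every $\sigma$.
\end{definition}

For instance, the sublattice of $\Z^n\otimes\Z^m$ spanned by the vectors $e_a\otimes e_b$, where $(a,b)$ runs through the edges of a bipartite graph, is balanced if, and only if, the degrees are constant on each side of the graph.

\begin{theorem}\label{balanced}
Let $E$ and $F$ be bundles of slope zero. Every balanced submodule $W\subset E\otimes F$ satisfies $\mu(W)\leq0$.
\end{theorem}
\begin{proof}
Fix $r\geq1$ and let $Z=E^{\otimes r}\otimes F^{\otimes r}$. By (S1) it has slope zero. We regard $Z$ as a lattice in $Z_\R$, which has dimension $D=d(nm)^r$, and we let $H$ be its operator.

For $1\leq i,j\leq r$ let $W_{ij}\subset Z$ be the submodule obtained by placing $W$ in the product of the $i$-th copy of $E$ and the $j$-th copy of $F$, and leaving all other factors unrestricted. It is isometric to $W\otimes(E\otimes F)^{\otimes(r-1)}$. Hence it has slope $\mu(W)$, and its real span has dimension $\alpha D$. Put $R_{ij}=P_{W_{ij}}-\alpha I$. By \eqref{slope} and Theorem~\ref{oper}\,b),
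\begin{equation}\label{each}
 \alpha D\,\mu(W)=\alpha D\big(\mu(W_{ij})-\mu(Z)\big)=\chi(W_{ij})-\alpha\chi(Z)\leq\tr(R_{ij}H).
\end{equation}

Next we show that
\begin{equation}\label{orth}
 \tr(R_{ij}R_{kl})=
 \begin{cases}
 \alpha(1-\alpha)D&\text{if }(i,j)=(k,l),\\
 0&\text{otherwise.}
 \end{cases}
\end{equation}
The first case holds because $P_{W_{ij}}$ is a projection of rank $\alpha D$. For the second we compute the trace on the complexification $\bigoplus_\sigma Z_\sigma$. On $Z_\sigma$ the operator $R_{ij}$ acts as $R_\sigma$ on the two chosen factors and as the identity on the others. If $j\neq l$, then $R_{kl}$ acts as the identity on the $j$-th copy of $F_\sigma$. Taking the trace over this copy first gives zero, since $\tr_FR_\sigma=0$. If $i\neq k$, we take the trace over the $i$-th copy of $E_\sigma$ and use $\tr_ER_\sigma=0$.

By \eqref{orth}, the sum $R=\sum_{i,j}R_{ij}$ satisfies $\tr R^2\leq r^2\alpha D$. We add the $r^2$ inequalities \eqref{each} and apply the Cauchy--Schwarz inequality, Theorem~\ref{oper}\,c) and Proposition~\ref{power}:
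\[
 r^2\alpha D\,\mu(W)\leq\sqrt{\tr R^2}\,\sqrt{\tr H^2}\leq r\sqrt{\alpha D}\,\sqrt{C_K(1+rv)D}.
\]
Therefore
\[
 \mu(W)\leq\frac1r\sqrt{\frac{C_K(1+rv)}\alpha}.
\]
The numbers $C_K$, $v$ and $\alpha$ do not depend on $r$, and we let $r\to\infty$.
\end{proof}

\section{The maximal slope of a tensor product}\label{proof}

It remains to produce a balanced submodule from a counterexample.

\begin{proposition}\label{zero}
If $E\in\Ss_n$ and $F\in\Ss_m$, then $\mumax(E\otimes F)\leq0$.
\end{proposition}
\begin{proof}
Suppose that this fails, and choose $n,m$ with $n+m$ minimal such that
\[
 \beta:=\sup\big\{\mumax(E\otimes F):\ E\in\Ss_n,\ F\in\Ss_m\big\}>0 .
\]
By (S5), $\mumax(E\otimes F)$ depends continuously on the inner products. Applying Lemma~\ref{compact} to a maximizing sequence, we see that $\beta$ is finite and is attained by some pair $E,F$. By (S3) there is a submodule $W\subset E\otimes F$ with $\mu(W)=\beta$.

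\smallskip\emph{Step 1. Small deformations of $E$ of slope zero are semistable.}
Assume that $E$ has a submodule $E'$ of slope zero with $0<\rk E'<n$. It is saturated, for otherwise its saturation would have positive slope. Clearly $E'$ is semistable. The quotient $E/E'$ has slope zero and is semistable as well, since by additivity of $\chi$ a submodule of positive slope would have a preimage of positive slope in $E$. By (S1), (S2) and the minimality of $n+m$,
\[
 \beta\leq\max\big\{\mumax(E'\otimes F),\ \mumax((E/E')\otimes F)\big\}\leq0,
\]
which is impossible.

Thus all non-zero submodules of $E$ of rank less than $n$ have negative slope. By (S3) these slopes are at most $-\eta$ for some $\eta>0$. By (S5) they remain negative under every sufficiently small change of the inner products. A submodule of rank $n$ never has larger slope than $E$. Hence every sufficiently small change which preserves $\mu(E)=0$ leaves $E$ in $\Ss_n$.

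\smallskip\emph{Step 2. The submodule $W$ is balanced.}
With the notation \eqref{Rdef}, put $S_\sigma=\tr_FR_\sigma$. These operators are self-adjoint, have trace zero, and form a family which is compatible with complex conjugation. For real $\varepsilon$ let $E_\varepsilon$ be the module $E$ with the inner products $\langle e^{\varepsilon S_\sigma}\cdot,\cdot\rangle_\sigma$. Since $\det e^{\varepsilon S_\sigma}=1$, we have $\mu(E_\varepsilon)=0$. By Step 1, $E_\varepsilon\in\Ss_n$ for small $|\varepsilon|$.

Let $W_\varepsilon$ be $W$ with the inner products induced by $E_\varepsilon\otimes F$. Then $\mu(W_\varepsilon)\leq\beta=\mu(W)$ for small $|\varepsilon|$, so $\chi(W_\varepsilon)$ has a local maximum at $\varepsilon=0$. On the other hand,
\begin{align*}
 \chi(W_\varepsilon)-\chi(W)
 &=-\frac12\sum_\sigma\log\det\Big(P_\sigma\big(e^{\varepsilon S_\sigma}\otimes I\big)\big|_{W_\sigma}\Big)\\
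 &=-\frac\varepsilon2\sum_\sigma\tr\big(P_\sigma(S_\sigma\otimes I)\big)+O(\varepsilon^2)
 =-\frac\varepsilon2\sum_\sigma\tr S_\sigma^2+O(\varepsilon^2).
\end{align*}
In the last step we used $\tr S_\sigma=0$ to replace $P_\sigma$ by $R_\sigma$. It follows that $\tr_FR_\sigma=S_\sigma=0$ for all $\sigma$. Exchanging the roles of $E$ and $F$ in both steps gives $\tr_ER_\sigma=0$.

\smallskip
Now Theorem~\ref{balanced} yields $\beta=\mu(W)\leq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By rescaling the norms as in (S5), Proposition~\ref{zero} shows that the tensor product of any two semistable bundles is semistable. Let $(E_i)$ and $(F_j)$ be the Harder--Narasimhan filtrations of $E$ and $F$, with slopes $a_1>a_2>\cdots$ and $b_1>b_2>\cdots$. Repeated use of (S1) and (S2) gives
\[
 \mumax(E\otimes F)\leq\max_{i,j}\mumax\big((E_i/E_{i-1})\otimes(F_j/F_{j-1})\big)=\max_{i,j}\,(a_i+b_j)=a_1+b_1 .
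\]
The submodule $E_1\otimes F_1$ has slope $a_1+b_1=\mumax(E)+\mumax(F)$, so equality holds.
\end{proof}

\section{Further consequences}\label{cons}

Theorem~\ref{main} determines all slopes of a tensor product. We keep the notation of the last proof.

\begin{corollary}\label{HN}
The Harder--Narasimhan filtration of $E\otimes F$ consists of the submodules
\[
 G_s=\sum_{a_i+b_j\geq s}E_i\otimes F_j,\qquad s\in\R,
\]
and its slopes are the numbers $a_i+b_j$.
\end{corollary}
\begin{proof}
The filtrations of $E$ and $F$ split as filtrations of modules, because their quotients are projective. Hence each $G_s$ is saturated, and $G_s/\bigcup_{s'>s}G_{s'}$ is canonically the direct sum of the modules $(E_i/E_{i-1})\otimes(F_j/F_{j-1})$ with $a_i+b_j=s$. Splitting the filtrations orthogonally at each $\sigma$ shows that this identification is an isometry onto the orthogonal sum. By Theorem~\ref{main} and (S2), the sum is zero or semistable of slope $s$. The claim follows from the uniqueness in (S3).
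\end{proof}

For the rest of this section $K=\Q$. The next statement returns to Brownian motion.

\begin{corollary}
Let $\Lambda_1,\dots,\Lambda_k$ be lattices all of whose sublattices have covolume at least one. Let $p_t$ be the density \eqref{poisson} belonging to $\Lambda_1\otimes\dots\otimes\Lambda_k$, and let $D$ be the rank of this lattice. Then
\[
 \sup_x|p_t(x)-1|\leq\tfrac12\qquad\text{for all}\quad t\geq100\,(\log D+2)^2 .
\]
\end{corollary}
\begin{proof}
By Theorem~\ref{main}, all sublattices of the tensor product have covolume at least one. For such a lattice the reverse Minkowski theorem \cite[Theorem 1.2]{RSD24} states that $\sum_\xi e^{-\pi t|\xi|^2}\leq3/2$ for $t=100(\log D+2)^2$; see also \cite{LRR} for a recent approach to that theorem. By \eqref{poisson} we have $|p_t(x)-1|\leq p_t(0)-1$, and $p_t(0)$ decreases in $t$.
\end{proof}

A non-singular integer matrix has determinant at least one in absolute value. We can extend this fact to tensors. For $k\geq2$ and $T\in\R^{n_1}\otimes\dots\otimes\R^{n_k}$ put
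\[
 \capa(T):=\inf\big\{|(g_1\otimes\dots\otimes g_k)T|^2:\ g_i\in\mathrm{SL}_{n_i}(\R)\big\}.
\]
For an $n\times n$ matrix this is $n|\det T|^{2/n}$.

\begin{corollary}\label{capacity}
If $T$ has integer entries, then either $\capa(T)=0$ or $\capa(T)\geq\max_in_i$.
\end{corollary}
\begin{proof}
Let $\capa(T)>0$ and assume that $n_1$ is the largest dimension. Fix $g=g_1\otimes\dots\otimes g_k$, and put $\Lambda_i=g_i\Z^{n_i}$ and $\Gamma=\Lambda_2\otimes\dots\otimes\Lambda_k$. The tensor $gT$ is a linear map $X$ which sends $\Lambda_1^*$ into $\Gamma$. The infimum of $|gT|^2$ over $g_1$ alone is $n_1\det(X^\top X)^{1/n_1}$. Hence $X$ is injective, and $W=X\Lambda_1^*$ satisfies
\begin{equation}\label{capW}
 |gT|^2\geq n_1e^{-2\chi(W)/n_1}\geq\capa(T).
\end{equation}
It suffices to show that $\chi(W)\leq0$.

Let $(\Gamma_a)$ be the Harder--Narasimhan filtration of $\Gamma$, with slopes $\mu_1>\mu_2>\cdots$. The lattice $(W\cap\Gamma_a)/(W\cap\Gamma_{a-1})$, of rank $w_a$ say, maps injectively and without increase of norms into the semistable lattice $\Gamma_a/\Gamma_{a-1}$. Therefore $\chi(W)\leq\omega:=\sum_aw_a\mu_a$.

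Let $S_\Gamma$ be the symmetric operator which acts as $\mu_a$ on the orthogonal complement of $\Gamma_{a-1}$ in the span of $\Gamma_a$. The corresponding operators $S_{\Lambda_i}$ have trace $\chi(\Lambda_i)=0$. By Corollary~\ref{HN}, $e^{-uS_\Gamma}=\bigotimes_{i\geq2}e^{-uS_{\Lambda_i}}$. So the second inequality in \eqref{capW} also holds for $e^{-uS_\Gamma}W$, and $\chi(e^{-uS_\Gamma}W)$ is bounded above. A basis of $W$ adapted to the filtration shows that $\chi(e^{-uS_\Gamma}W)=u\omega+O(1)$ as $u\to\infty$. Thus $\omega\leq0$.
\end{proof}

\begin{remark}
The operator $S_\Gamma$ also has the properties stated in Theorem~\ref{oper}\,b). This follows by summation by parts from $\rk(U\cap\Gamma_a)\leq\tr(P_UP_{\Gamma_a})$. In this sense the family $\delta_t$ provides a counterpart of the Harder--Narasimhan filtration which depends smoothly on the inner product. By Theorem~\ref{oper}\,a), it also controls the sublattices at every finite time.
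\end{remark}

\section{Towards other tensor operations}\label{out}

Theorem~\ref{main} gives $\mumax(E^{\otimes k})=k\,\mumax(E)$. For $k\leq\rk E$, antisymmetrization embeds the exterior power $\bigwedge^kE$ into $E^{\otimes k}$ and multiplies all norms by $\sqrt{k!}$. Hence
\[
 \mumax\Big(\bigwedge\nolimits^kE\Big)\leq k\,\mumax(E)+\tfrac12\log k!\,,
\]
with an error which does not depend on the rank of $E$. We do not know whether the error can be removed, that is, whether exterior powers of semistable bundles are semistable. Theorem~\ref{oper} applies to any lattice, but we have no substitute for the $r^2$ isometric copies of $W$ used in Section~\ref{bal}.

\begin{thebibliography}{99}\small
\bibitem{And} Y.~Andr\'e, On nef and semistable hermitian lattices, and their behaviour under tensor product, \emph{Tohoku Math. J.} \textbf{63} (2011).
\bibitem{Ban} W.~Banaszczyk, New bounds in some transference theorems in the geometry of numbers, \emph{Math. Ann.} \textbf{296} (1993).
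\bibitem{Bos} J.-B.~Bost, \emph{Theta Invariants of Euclidean Lattices and Infinite-Dimensional Hermitian Vector Bundles over Arithmetic Curves}, Birkh\"auser, 2020.
\bibitem{BC} J.-B.~Bost and H.~Chen, Concerning the semistability of tensor products in Arakelov geometry, \emph{J. Math. Pures Appl.} \textbf{99} (2013).
\bibitem{BK} J.-B.~Bost and K.~K\"unnemann, Hermitian vector bundles and extension groups on arithmetic schemes. I. Geometry of numbers, \emph{Adv. Math.} \textbf{223} (2010).
\bibitem{Che} H.~Chen, Maximal slope of tensor product of Hermitian vector bundles, \emph{J. Algebraic Geom.} \textbf{18} (2009).
\bibitem{CN} R.~Coulangeon and G.~Nebe, Slopes of Euclidean lattices, tensor product and group actions, \emph{Israel J. Math.} \textbf{235} (2020).
\bibitem{GR} \'E.~Gaudron and G.~R\'emond, Minima, pentes et alg\`ebre tensorielle, \emph{Israel J. Math.} \textbf{195} (2013).
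\bibitem{Gin} J.~Ginibre, General formulation of Griffiths' inequalities, \emph{Comm. Math. Phys.} \textbf{16} (1970).
\bibitem{Gra} D.~R.~Grayson, Reduction theory using semistability, \emph{Comment. Math. Helv.} \textbf{59} (1984).
\bibitem{Hoe} W.~Hoeffding, A class of statistics with asymptotically normal distribution, \emph{Ann. Math. Statist.} \textbf{19} (1948).
\bibitem{JKLS} N.~Jacob, V.~Knopova, S.~Landwehr and R.~L.~Schilling, A geometric interpretation of the transition density of a symmetric L\'evy process, \emph{Sci. China Math.} \textbf{55} (2012).
\bibitem{KN} G.~Kempf and L.~Ness, The length of vectors in representation spaces, in: \emph{Algebraic Geometry}, Lecture Notes in Math. \textbf{732}, Springer, 1979.
\bibitem{LRR} B.~Letwin, V.~Reis and T.~Rothvoss, Strongly log-concave measures and lattices, arXiv:2610.29238 (2026).
\bibitem{NS} M.~S.~Narasimhan and C.~S.~Seshadri, Stable and unitary vector bundles on a compact Riemann surface, \emph{Ann. of Math.} \textbf{82} (1965).
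\bibitem{RSD17} O.~Regev and N.~Stephens-Davidowitz, An inequality for Gaussians on lattices, \emph{SIAM J. Discrete Math.} \textbf{31} (2017).
\bibitem{RSD24} O.~Regev and N.~Stephens-Davidowitz, A reverse Minkowski theorem, \emph{Ann. of Math.} \textbf{199} (2024).
\bibitem{Rem} G.~R\'emond, Action de groupe et semi-stabilit\'e du produit tensoriel, \emph{Confluentes Math.} \textbf{11} (2019).
\bibitem{SW} U.~Shapira and B.~Weiss, Stable lattices and the diagonal group, \emph{J. Eur. Math. Soc.} \textbf{18} (2016).
\bibitem{Stu} U.~Stuhler, Eine Bemerkung zur Reduktionstheorie quadratischer Formen, \emph{Arch. Math.} \textbf{27} (1976).
\end{thebibliography}

\end{document}
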